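\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{question}[equation]{Question}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\MM}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Maximal Averages with Critical Fourier Decay]{Sparse Bounds for Maximal Averages \\ on the Line with Critical Fourier Decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much Fourier decay a measure on the line needs in order to guarantee a maximal theorem. Let $\mu$ be a compactly supported probability measure with $|\widehat\mu(\xi)|\lesssim|\xi|^{-1/2}$. Then the operator
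\[
\sup_{r>0}\int |f(x+ra)|\,d\mu(a)
\]
is bounded on $L^p(\R)$ for all $p>2$, and obeys sparse and weighted bounds. This is the endpoint of a theorem of Rubio de Francia, and it applies to singular measures. If the decay is weakened by any factor tending to infinity, every $L^p$ bound with $p<\infty$ can fail. The two results answer a question of {\L}aba and Pramanik.
\end{abstract}

\maketitle

\section{Introduction}

For a compactly supported probability measure $\mu$ on $\R^d$, differentiation of integrals along the dilates of $\mu$ is governed by the maximal operator
\[
\MM_\mu f(x):=\sup_{r>0}\int|f(x+ra)|\,d\mu(a).
\]
The basic general result about it is due to Rubio de Francia \cite{RdF}.

\begin{theorem}\label{t:RdF}
If $|\widehat\mu(\xi)|\lesssim|\xi|^{-\alpha}$ for some $\alpha>1/2$, then $\MM_\mu$ is bounded on $L^p(\R^d)$ for $p>1+\frac1{2\alpha}$.
\end{theorem}

This contains Stein's spherical maximal theorem \cite{St} in dimensions $d\geq3$. The circle has $\alpha=1/2$, and Bourgain's theorem for it \cite{Bo} relies on geometry as well as decay.

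On the line, Theorem~\ref{t:RdF} says nothing about singular measures, since its hypothesis forces $\mu\in L^2$. The first singular measures with a bounded maximal operator were built by {\L}aba and Pramanik \cite{LP}, on Cantor sets of dimension greater than $2/3$. Shmerkin and Suomala \cite{SS} lowered the dimension to anything above $1/2$, and improved the exponents. Both papers treat particular random measures, by estimating multiple intersections. {\L}aba \cite{La} obtained bounds with a loss of derivatives by decoupling, and remarked that it is unclear how to bring Fourier decay into the argument. The following was asked in \cite[\S1.3.2]{LP}.

\begin{question}\label{q}
Does Theorem~\ref{t:RdF} have an analogue for singular measures on the line? In particular, can a maximal inequality be deduced solely from Fourier decay with some exponent $\alpha<1/2$?
\end{question}

We show that the answers are yes and no, respectively, and locate the threshold exactly. The first theorem assumes nothing about $\mu$ beyond the critical decay.

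\begin{theorem}\label{t:main}
Let $\mu$ be a compactly supported probability measure on $\R$ with
\begin{equation}\label{e:decay}
|\widehat\mu(\xi)|\lesssim|\xi|^{-1/2}.
\end{equation}
Then the following hold.
\begin{enumerate}
\item $\MM_\mu$ is bounded on $L^p(\R)$ for all $2<p\le\infty$.
\item Let $2<p<\infty$ and $1<q<\infty$. For compactly supported $f$ and $g$, with $f$ continuous and $g$ bounded, there is a sparse collection $\mathcal S$ with
\[
|\langle\MM_\mu f,g\rangle|\lesssim\Pi_{\mathcal S,p,q'}(f,g).
\]
\end{enumerate}
In particular, $\MM_\mu$ is bounded on $L^p(w)$ for $2<p<\infty$ and $w\in A_{p/2}$.
\end{theorem}

The sparse form is defined in \S\ref{s:sparse}. By the usual density argument, $\int f(x+ra)\,d\mu(a)\to f(x)$ almost everywhere as $r\to0$, for Borel $f\in L^p_{\rm loc}$ and $p>2$. Measures that satisfy \eqref{e:decay} and are supported on compact null sets exist by the theorem of Ivashev-Musatov, see \cite{Ko}.

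The range $p>2$ is sharp. The measure $\frac12(a-1)^{-1/2}\,da$ on $[1,2]$ satisfies \eqref{e:decay}. For the $L^2$ function $f(y)=|y|^{-1/2}(\log1/|y|)^{-1}\one_{|y|<1/2}$, the choice $r=-x$ gives $\MM_\mu f(x)=\infty$ for all $x<0$.

The second theorem says that \eqref{e:decay} cannot be relaxed at all.

\begin{theorem}\label{t:counter}
Let $\omega:[0,\infty)\to[1,\infty)$ tend to infinity. There are a probability measure $\mu$ on $[1,2]$ and a Borel set $F$ of Lebesgue measure zero with these properties.
\begin{enumerate}
\item $|\widehat\mu(\xi)|\lesssim\omega(|\xi|)\,|\xi|^{-1/2}$.
\item For every $x\in\R$ there is an $r>0$ so that $x+ra\in F$ for $\mu$-almost every $a$.
\end{enumerate}
In particular, $\MM_\mu$ is unbounded on $L^p(\R)$ for every $p<\infty$.
\end{theorem}

So, for nondecreasing $\omega\ge 1$, the bound (1) guarantees a maximal inequality for some finite $p$ if and only if $\omega$ is bounded. Cantor sets with a property like (2) were found earlier by M\'ath\'e, see \cite[Theorem 3.2]{Ke}. What is new here is the Fourier decay.

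\bigskip

Our starting point is the method of Krause and Lacey \cite{KL} for random discrete Carleson operators. They control a supremum over a set of parameters by a Sobolev embedding, whose cost is measured by the Minkowski dimension of the set. When that dimension is strictly less than twice the exponent of Fourier decay, the $k$th dyadic piece of the operator decays geometrically on $\ell^2$. Interpolation with a crude bound then yields a sparse bound. Theorem~\ref{t:main} is the case of equality: the dilations form a set of dimension one, the exponent is $1/2$, and the Sobolev bound has no decay in $k$. We recover the method by proving an inverse theorem for the Sobolev bound, Lemma~\ref{l:inverse}. The bound can only be nearly attained along a few lines in the $(x,r)$ plane. We therefore decompose the operator by the number of lines needed to follow the graph of the maximizing dilation $r(x)$, and obtain decay in that parameter.

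Several other ideas are borrowed. The inverse theorem is related to the combinatorics of the affine group, which goes back to Elekes \cite{El}. The decomposition by the density of a graph follows Fefferman's proof of Carleson's theorem \cite{Fe}. Lemma~\ref{l:line} is a form of the inequality of Chang, Wilson and Wolff \cite{CWW}, and we use it as Grafakos, Honz\'ik and Seeger \cite{GHS} do, to take a maximum over finitely many operators. Sparse bounds for spherical maximal functions are due to Lacey \cite{Lac}. The measure in Theorem~\ref{t:counter} is an infinite product in the manner of Kaufman \cite{Ka}.

\section{Preliminaries}

\subsection{Notation}

We write $e(t)=e^{2\pi it}$. Constants implied by $\lesssim$ and $O(\cdot)$ may depend on $\mu$ and on the exponents involved, and $c>0$ is a small constant of the same kind. The Hardy--Littlewood maximal function is $M$, and $M_pf=(M|f|^p)^{1/p}$. A \emph{strip of radius $w$} is the closed $w$-neighborhood of a line in the plane.

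Until \S\ref{s:counter}, the measure $\mu$ satisfies \eqref{e:decay} and, after a dilation, is supported in $[-1,1]$. For $z=(x,r)$, let $\mu_z$ be the image of $\mu$ under $a\mapsto x+ra$, and let $Af(z)=\int f\,d\mu_z$. Set
\[
Q=[0,1)\times[1,2),\qquad Q^*=[-1,2]\times[\tfrac12,3].
\]
For a dyadic interval $I$, let $Q_I$ and $Q_I^*$ be their images under $(x,r)\mapsto(\inf I+|I|x,|I|r)$. Statements made for $I=[0,1)$ are transferred to other intervals by this map.

It suffices to prove norm inequalities for continuous $f$ of compact support. They extend to nonnegative lower semicontinuous functions by monotone convergence, and then to Borel functions by majorization.

\subsection{Fourier Transform}

Let $\widehat f(\xi)=\int f(y)e(-\xi y)\,dy$. Fix a smooth even $\phi$ with $\one_{[-1,1]}\le\phi\le\one_{[-2,2]}$. Let $P_{\le k}$ have multiplier $\phi(2^{-k}\xi)$, and put
\[
P_k=P_{\le k}-P_{\le k-1},\qquad u_k=AP_kf.
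\]
Convolving \eqref{e:decay} with the Fourier transform of a bump function shows that $a\,d\mu(a)$ also satisfies \eqref{e:decay}, and that
\begin{equation}\label{e:cut}
\Bigl|\int\phi(D(a-a_0))e(-\xi a)\,d\mu(a)\Bigr|\lesssim(D+|\xi|)^{-1/2},\qquad D\geq1,\ a_0\in\R.
\end{equation}
Fourier inversion and Cauchy--Schwarz give
\begin{equation}\label{e:band}
|u_k|+2^{-k}|\nabla u_k|\lesssim\min\{\|P_kf\|_2,\|f\|_\infty\}\qquad\text{on }Q^*.
\end{equation}
The decay of the kernel of $P_k$ gives, for $k\geq0$,
\begin{equation}\label{e:tail}
|u_k|\lesssim2^{-k}\int\frac{|f(y)|}{1+y^2}\,dy\quad\text{on }Q^*,\qquad\text{if $f=0$ on }[-9,9].
\end{equation}

We use the Sobolev embedding in the form of a level set estimate. For $N\geq1$, a \emph{cell} is a square of the grid $N^{-1}\Z^2$. Let $\mathcal G_N$ consist of the smooth $g$ supported in $[-12,12]$ with
\[
\|g\|_2\le1,\qquad\|g'\|_2\le N,\qquad\|\widehat g\|_\infty\le N^{-1/2},
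\]
and write $W_{g,h}(x,r)=\int g(x+ra)\overline{h(a)}\,da$.

\begin{lemma}\label{l:sob}
Let $g,h\in\mathcal G_N$ and $0<\delta<1$. In each horizontal row, at most $O(\delta^{-4})$ cells contain a point with $\frac16\le r\le6$ and $|W_{g,h}|\geq\delta$.
\end{lemma}

\begin{proof}
For $\frac17\le r\le7$ we have $|\nabla W_{g,h}|\lesssim N$, and $\int|W_{g,h}(x,r)|^2dx\le N^{-1}$ by Plancherel. Each of the cells gives a disc of radius $c\delta/N$ on which $|W_{g,h}|\geq\delta/2$. The discs have bounded overlap, and lie in a horizontal band over which $|W_{g,h}|^2$ has integral $O(N^{-2})$.
\end{proof}

Thus the large values occupy $O(\delta^{-4}N)$ cells, which is just enough to cover the graph of a function $r(x)$. The next Lemma says which graphs can occur.

\begin{lemma}\label{l:inverse}
Let $N=2^k\geq1$ and $0<\eta<1$. The set
\[
\{z\in Q^*:|u_k(z)|>\eta\|P_kf\|_2\}
\]
is covered by $O(\eta^{-100})$ strips of radius $1/N$, together with at most $\eta N$ cells.
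\end{lemma}

\begin{proof}
We can assume that $\|P_kf\|_2=1$, and that $N\geq C\eta^{-100}$ with $C$ large, since otherwise the strips can cover $Q^*$.

The part of $\widehat{P_kf}$ that exceeds $C'\eta^{-1}N^{-1/2}$ in modulus has $L^1$ norm at most $\eta N^{1/2}/C'$. For a suitable $C'$ it contributes at most $\eta/4$ to $u_k$, by \eqref{e:decay}. Remove it, and call the remaining function $g$. On $Q^*$ we have $Ag=W_{g,h}$, where $h=(P_{\le k+3}-P_{\le k-3})\mu$. Multiply $h$ by a smooth cutoff that is $1$ on $[-2,2]$ and supported in $[-3,3]$. This changes $W_{g,h}$ by $O(1/N)$. Then multiply $g$ by a cutoff that is $1$ on $[-10,11]$ and supported in $[-12,12]$, which changes nothing on $Q^*$. After normalizing, we have $g,h\in\mathcal G_N$ with $|W_{g,h}|\geq\delta:=c\eta^2$ on the set in question.

Choose one point of the set from each cell that meets it. There are $O(\delta^{-4}N)$ chosen points, by Lemma~\ref{l:sob}. We claim that if $Z$ is any set of at least $\eta N$ of them, then
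\begin{equation}\label{e:claim}
\text{a strip of radius $O(\delta^{-8}\eta^{-1}/N)$ contains $\gtrsim\delta^{36}\eta^2N$ points of $Z$.}
\end{equation}
Given this, remove such strips until fewer than $\eta N$ points remain. That takes $O(\eta^{-82})$ steps. Each strip, along with the cells that meet it, is covered by $O(\eta^{-17})$ strips of radius $1/N$. So the Lemma follows.

To prove \eqref{e:claim}, identify $(x,r)$ with the affine map $\gamma(a)=x+ra$. For $\gamma\in Z$, both $|\langle g\circ\gamma,h\rangle|$ and $|\langle h\circ\gamma^{-1},g\rangle|$ are $\gtrsim\delta$. So the bounded vectors
\[
V_\gamma=(g\circ\gamma)\otimes(h\circ\gamma^{-1})\in L^2(\R^2)
\]
satisfy $|\langle V_\gamma,h\otimes g\rangle|\gtrsim\delta^2$. By Cauchy--Schwarz, $\sum_{\gamma,\gamma'}|\langle V_\gamma,V_{\gamma'}\rangle|\gtrsim\delta^4(\#Z)^2$. Hence there are $\gtrsim\delta^4(\#Z)^2$ pairs for which, simultaneously,
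\[
|W_{g,g}(\gamma'\gamma^{-1})|\gtrsim\delta^4\qquad\text{and}\qquad|W_{h,h}(\gamma^{-1}\gamma')|\gtrsim\delta^4.
\]
Each row contains $O(\delta^{-4})$ points of $Z$, so at least half of these pairs have $|r-r'|\geq c\delta^8\eta$. Keep only those.

The two quotients have the same dilation $\lambda=r'/r$. Namely,
\[
\gamma'\gamma^{-1}=(x'-\lambda x,\lambda),\qquad\gamma^{-1}\gamma'=\bigl((x'-x)/r,\lambda\bigr).
\]
By Lemma~\ref{l:sob}, there are only $O(N\delta^{-32})$ possibilities for the pair of cells that contain them. So there are $\lambda_0,b_1,b_2$, with $|\lambda_0-1|\gtrsim\delta^8\eta$, such that $\gtrsim\delta^{36}\eta^2N$ pairs satisfy
\[
\lambda=\lambda_0+O(1/N),\quad x'-\lambda x=b_1+O(1/N),\quad x'-x=b_2r+O(1/N).
\]
Each $\gamma$ occurs in $O(1)$ of these pairs. Subtracting the last two equations gives $(\lambda_0-1)x-b_2r+b_1=O(1/N)$, which proves \eqref{e:claim}.
\end{proof}

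\subsection{Sparse Operators}\label{s:sparse}

Call a collection $\mathcal S$ of intervals \emph{sparse} if each $I\in\mathcal S$ contains a set of measure at least $|I|/18$, these sets being disjoint. With $\langle f\rangle_{I,p}=(|I|^{-1}\int_I|f|^p)^{1/p}$, set
\[
\Pi_{\mathcal S,p,q'}(f,g)=\sum_{I\in\mathcal S}\langle f\rangle_{I,p}\langle g\rangle_{I,q'}|I|.
\]
We quote \cite[Proposition 6.4]{BFP}, in which $A_t$ and $RH_t$ are the Muckenhoupt and reverse H\"older classes.

\begin{theorem}\label{t:wts}
If $1\le p<t<q$ and $w\in A_{t/p}\cap RH_{(q/t)'}$, then, uniformly over sparse $\mathcal S$,
\[
\Pi_{\mathcal S,p,q'}(f,g)\lesssim\|f\|_{L^t(w)}\|g\|_{L^{t'}(w^{1-t'})}.
\]
\end{theorem}

If $t>2$ and $w\in A_{t/2}$, this hypothesis holds for $p>2$ close to $2$ and $q$ large. So all of Theorem~\ref{t:main} follows from its sparse bound.

\section{The Proof of Theorem \ref{t:main}}

We reduce the sparse bound to a local estimate. Let $\mathcal I$ be a finite collection of dyadic subintervals of $[0,1)$, and let $E_I\subset I$, for $I\in\mathcal I$, be disjoint measurable sets with union $E$. Let $z(x)=(x,r(x))$ be measurable, with $z(x)\in Q_I$ for $x\in E_I$. Fix $k^*$ so that $2^{k^*}|I|\geq1$ for all $I\in\mathcal I$, and set
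\[
[f]_p:=\max_{I\in\mathcal I}\inf_IM_pf.
\]
No constant below depends on these data.

\begin{lemma}\label{l:main}
Let $2<p<\infty$ and $1<q<\infty$. For bounded Borel $f$ supported in $[-4,5]$,
\[
\|AP_{\le k^*}f(z(x))\|_{L^q(E)}\lesssim[f]_p.
\]
\end{lemma}

To deduce the sparse bound, take $f,g\geq0$. By monotone convergence it is enough to bound $\int Af(x,r(x))g(x)\,dx$, where $r(x)$ takes finitely many values. Let $E_I=\{x:(x,r(x))\in Q_I\}$. Cover the support of $g$ by two dyadic intervals longer than $\max r$, and let $I_0$ be one of them. For $I\subset I_0$ and $x\in E_I$, the measure $\mu_{z(x)}$ is supported in $5I_0$. There $f$ is the bounded limit of $P_{\le k^*}f_0$, where $f_0=f\one_{9I_0}$. Let $\mathcal B$ be the maximal dyadic subintervals of $I_0$ contained in $\{M_pf_0>C\langle f\rangle_{9I_0,p}\}$. For large $C$ they cover at most half of $I_0$. By Lemma~\ref{l:main} and H\"older's inequality, the sets $E_I$, with $I\subset I_0$ not contained in a member of $\mathcal B$, contribute
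\[
\lesssim\langle f\rangle_{9I_0,p}\langle g\rangle_{9I_0,q'}|I_0|.
\]
Repeat this in each member of $\mathcal B$. The ninefold dilates of the selected intervals are sparse.

\medskip

We turn to Lemma~\ref{l:main}, where we can take $q\geq16$. From now on $n\geq1$ is a power of two, and non-vertical lines are viewed as affine functions. The decomposition is built on this selection of lines.

\begin{lemma}\label{l:select}
Let $I=[0,1)$, and $\nu(S)=|\{x\in E_I:z(x)\in S\}|$. There are an absolute constant $C_0\geq8$ and a set of fewer than $2n$ lines, each passing within $1/8$ of $Q$, with this property. If $S$ is a strip of dyadic radius $2^{-k^*}\le w\le1/(8n)$ and $\nu(S)\geq1/n$, then one of the lines $\ell$ satisfies
\begin{equation}\label{e:cover}
|r-\ell(x)|\le C_0n^3w\qquad\text{for all }(x,r)\in S\cap Q.
\end{equation}
\end{lemma}

\begin{proof}
Such a strip has slope at most $2n$ in absolute value, since the projection of $S\cap Q$ to the $x$ axis has length at least $1/n$. As long as there are such strips for which \eqref{e:cover} fails for all lines chosen so far, take one of least radius and choose its central line.

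Suppose that a chosen $S$, of radius $w$, and an earlier $S'$ had $\nu(S\cap S')>1/(4n^2)$. Their central lines would differ by $O(nw)$ at two points of $[0,1]$ that are $1/(4n^2)$ apart, hence by $O(n^3w)$ on $[0,1]$. Then $S$ would not have been chosen. So $2n$ chosen strips would have a union of $\nu$-measure at least $2-\binom{2n}2/(4n^2)>1$, which is impossible.
\end{proof}

Let $\LL_n=\LL_n(I)$ consist of the line $r=1$ and the lines selected for $1,2,4,\dots,n$. It has at most $4n$ elements. For $x\in E_I$ put
\[
d_n(x)=\min_{\ell\in\LL_n}|r(x)-\ell(x)|,\qquad\kappa_n(x)=\max\{k\le k^*:2^kd_n(x)\le C_0n^3\}.
\]
Since $d_n\le1$, the integers $\kappa_n(x)\geq 0$ increase to $k^*$ as $n$ grows. By Lemma~\ref{l:select},
\begin{equation}\label{e:light}
\begin{gathered}
\text{if $\kappa_n(x)<k\le k^*$, then $2^k>C_0n^3$, and}\\
\text{every strip $S\ni z(x)$ of radius $2^{-k}$ has $\nu(S)<1/n$.}
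\end{gathered}
\end{equation}
Make these definitions for each $I\in\mathcal I$ by rescaling. For $x\in E_I$ and $|I|=2^{-j}$, let
\[
T_nf(x)=\sum_{j<k\le\kappa_n(x)}u_k(z(x)).
\]
For dyadic $\theta\le1$, let $\mathcal I_\theta$ be the intervals with $\theta/2<|E_I|/|I|\le\theta$, and let $E_\theta$ be the union of their sets $E_I$. Disjointness gives
\begin{equation}\label{e:pack}
\sum_{I\in\mathcal I_\theta}|I|\le2/\theta.
\end{equation}
With a large integer $B$ to be chosen, we write on $E_\theta$
\begin{align}
AP_{\le k^*}f(z(x))&=AP_{\le j}f(z(x))\label{e:D0}\\
&\quad+\sum_{n\geq\theta^{-B}}(T_{2n}-T_n)f(x)\label{e:D1}\\
&\quad+T_{\theta^{-B}}f(x).\label{e:D2}
\end{align}
The term \eqref{e:D0} is pointwise $O([f]_p)$. The term \eqref{e:D1} will be small because of Lemma~\ref{l:inverse}, and \eqref{e:D2} because of orthogonality between scales. In each case we first bound a square function. The next Lemma passes from the square function to the sum, along a single line.

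\begin{lemma}\label{l:line}
Let $|f|\le1$, $D\geq10$ and $2^{k_0}\geq D^3$. Let $G$ be a measurable subset of a line, contained in $[0,1]\times[\frac34,\frac94]$, and let $K:G\to\Z$ be bounded and measurable. Suppose that
\[
\sum_{k_0<k\le K(z)}\ \sup_{|z'-z|\le D^22^{-k}}|u_k(z')|^2\le\eta^2,\qquad z\in G.
\]
Then, with respect to arclength, and for $1<q<\infty$,
\[
\Bigl\|\sum_{k_0<k\le K(z)}u_k(z)\Bigr\|_{L^q(G)}\lesssim(\eta+D^{-1/2})\log D.
\]
\end{lemma}

\begin{proof}
Parametrize the line by $(x_0+t\cos\vartheta,r_0+t\sin\vartheta)$, so that $G$ becomes a subset of $[-2,2]$. The point $x+ra$ moves with velocity
\[
m(a)=\cos\vartheta+a\sin\vartheta.
\]
We first remove the part of $\mu$ where this is small, namely $\mu''=\phi(Dm(a))\mu$. It vanishes unless $|\sin\vartheta|\geq1/2$. So it is supported in an interval of length $O(1/D)$, and by \eqref{e:cut} it has mass $O(D^{-1/2})$ and satisfies \eqref{e:decay}. Let $u_k''$ be its contribution to $u_k$. By telescoping, a sum of consecutive $u_k''$ is $O(D^{-1/2})$.

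Fix $z\in G$. For $|z'-z|\le1/D$, the measures $\mu''_{z'}$ are supported in one interval $J$ of length comparable to $1/D$. Apply \eqref{e:band}, for $\mu''$, to $f\one_{3J}$, and use the decay of the kernel of $P_k$ for the rest of $f$. This gives
\[
|u_k''(z')|\lesssim\|P_k(f\one_{3J})\|_2+D2^{-k}.
\]
The squares of the right side sum over $k>k_0$ to $O(1/D)$.

Let $F_k(t)$ be the restriction of $u_k-u_k''$ to the line. These functions are uniformly bounded on $\R$. They satisfy the square function hypothesis with $\eta$ replaced by $\eta_1=O(\eta+D^{-1/2})$. The spectrum of $F_k$ lies in $2^{k-1}/D\le|\xi|\le2^{k+2}$. So $F_k=\Delta_kF_k$, where $\Delta_k=P_{\le k+2}-P_{\le k-d-2}$ and $d=\lceil\log_2D\rceil$.

Let $\Omega_k$ be the open $D^22^{-k}$-neighborhood of $\{t\in G:K(t)\geq k\}$. Then
\[
\sum_{k>k_0}|F_k\one_{\Omega_k}|^2\le\eta_1^2\one_{[-3,3]}.
\]
Indeed, given $s$, take the largest $k$ with $s\in\Omega_k$, and use the hypothesis at a point $t$ that witnesses this. Divide the integers $k$ into residue classes modulo $d+10$. Within a class the multipliers of the $\Delta_k$ are supported in separated annuli. So the Littlewood--Paley inequality holds uniformly in $d$, and every partial sum of $\sum_k\Delta_k(F_k\one_{\Omega_k})$ is dominated by the maximal function of the full sum. Therefore
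\[
\Bigl\|\sup_K\Bigl|\sum_{k_0<k\le K}\Delta_k(F_k\one_{\Omega_k})\Bigr|\Bigr\|_q\lesssim\eta_1\log D.
\]

It remains to consider $F_k\one_{\Omega_k^c}$. The kernel of $\Delta_k$ is $O(D2^{-k}t^{-2})$. Set
\[
\delta(s)=\inf_{t\in G}\max\{|s-t|,D^22^{-K(t)}\}.
\]
If $s\notin\Omega_k$, then $D^22^{-k}\le\min\{\delta(s),1\}$. If in addition $t\in G$ and $k\le K(t)$, then $|s-t|\geq\delta(s)$. Summing a geometric series, we find for $t\in G$ that
\[
\sum_{k_0<k\le K(t)}|\Delta_k(F_k\one_{\Omega_k^c})(t)|\lesssim\frac1D\int_{|s-t|\geq\delta(s)}\frac{\min\{\delta(s),1\}}{|s-t|^2}\,ds.
\]
The integral over $|s|>5$ is $O(1)$. The integral over $|s|\le5$, paired with a function $g(t)$, is $\lesssim\int_{-5}^5Mg\lesssim\|g\|_{q'}$. So this term has $L^q(G)$ norm $O(1/D)$.
\end{proof}

We draw two conclusions. The first is the crude bound against which we will interpolate.

\begin{corollary}\label{c:crude}
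For all $p>2$, $q<\infty$ and $\epsilon>0$,
\begin{align}
\|T_nf\|_{L^q(E_I)}&\lesssim n^\epsilon|I|^{1/q}[f]_p,\label{e:crude1}\\
\|T_{\theta^{-B}}f\|_{L^q(E_\theta)}&\lesssim_B\theta^{-\epsilon}[f]_p.\label{e:crude2}
\end{align}
\end{corollary}

\begin{proof}
By H\"older's inequality we can take $q$ as large as we like. Then \eqref{e:crude2} follows from \eqref{e:crude1} and \eqref{e:pack}. For \eqref{e:crude1}, rescale to $I=[0,1)$. By \eqref{e:tail} we can assume that $f$ is supported in $[-9,9]$, with $\|f\|_p\le1$.

Consider $G$ and $K$ as in Lemma~\ref{l:line}. Use \eqref{e:band} both to verify the hypothesis of that Lemma and to bound the first $O(\log D)$ terms. We get
\[
\Bigl\|\sum_{0<k\le K(z)}u_k(z)\Bigr\|_{L^q(G)}\lesssim(\|f\|_2+D^{-1/2}\|f\|_\infty)\log D.
\]
Write $f=\sum_{i\geq0}f_i$, where $f_0=f\one_{|f|\le1}$ and $f_i=f\one_{2^{i-1}<|f|\le2^i}$. Then $\|f_i\|_2\lesssim2^{-i(p-2)/2}$. Taking $D=16^{i+1}$ for $f_i$ and summing shows that the left side is $O(1)$.

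In $T_nf(x)$ there are $O(\log2n)$ terms with $2^kd_n(x)>1/4$, and each is $O(1)$. In the other terms, replace $z(x)$ by $(x,\ell(x))$, where $\ell\in\LL_n$ attains $d_n(x)$. By \eqref{e:band} the total error is $O(1)$. There are at most $4n$ lines, so $\|T_nf\|_{L^q(E_I)}\lesssim\log2n+n^{1/q}$.
\end{proof}

The interpolation takes this form. If $[f]_p=1$, $2<p_1<p$ and $t\geq1$, then splitting $f$ at height $t$ gives
\begin{equation}\label{e:interp}
f=f'+f'',\qquad\|f'\|_\infty\le t,\qquad[f'']_{p_1}\le t^{1-p/p_1}.
\end{equation}
Apply Corollary~\ref{c:crude} to $f''$, with $t$ a small power of $n$ or of $1/\theta$. We see that a power gain in terms of $\|f\|_\infty$ implies a smaller power gain in terms of $[f]_p$.

For the second conclusion, given $D$ and $x\in E_I$, put
\[
u_k^*(x)=\sup\{|u_k(z)|:z\in Q_I^*,\ |z-z(x)|\le2D^22^{-k}\}.
\]

\begin{corollary}\label{c:small}
Let $I=[0,1)$, $|f|\le1$, $\epsilon>0$ and $\max\{10,n^\epsilon\}\le D\le n$. Let $E'\subset E_I$, and let $k_1\geq0$ be a measurable function on $E'$ that takes $O(n^3)$ integer values. If $\sum_{k_1(x)<k\le\kappa_n(x)}u_k^*(x)^2\le1/D$ on $E'$, then
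\[
\Bigl\|\sum_{k_1(x)<k\le\kappa_n(x)}u_k(z(x))\Bigr\|_{L^q(E')}\lesssim_{\epsilon,q}D^{-1/4}.
\]
\end{corollary}

\begin{proof}
There are $O(\log n)$ terms with $2^k\le2D^3$ or $2^kd_n(x)>1/n$, and each is at most $D^{-1/2}$. In the others, replace $z(x)$ by $(x,\ell(x))$ as before, with total error $O(1/n)$. Divide $E'$ into $O(n^4)$ sets according to $\ell$ and $k_1$. On each, Lemma~\ref{l:line} applies with $\eta=D^{-1/2}$. The resulting bound is $O(n^{4/q}D^{-1/2}\log n)$, and we can take $q$ large.
\end{proof}

Now we can treat the term \eqref{e:D1}.

\begin{lemma}\label{l:D1}
There is a $c_1=c_1(p,q)>0$ so that
\[
\|(T_{2n}-T_n)f\|_{L^q(E_I)}\lesssim n^{-c_1}|I|^{1/q}[f]_p.
\]
\end{lemma}

\begin{proof}
Rescale to $I=[0,1)$. By \eqref{e:crude1} and \eqref{e:interp}, we can assume that $n$ is large and $|f|\le1$, and it suffices to obtain a bound $n^{-c}$. By \eqref{e:tail} and \eqref{e:light}, we can also assume that $f$ is supported in $[-9,9]$. Take $D=n^{1/1000}$ and $\eta=n^{-1/101}$.

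Fix $k\le k^*$, and consider the $x$ with $\kappa_n(x)<k$ and $u_k^*(x)>\eta\|P_kf\|_2$. By Lemma~\ref{l:inverse}, $z(x)$ is either within $2D^22^{-k}$ of one of at most $\eta2^k$ cells, or lies in one of $O(D^2\eta^{-100})$ strips of radius $2^{-k}$. By \eqref{e:light}, these $x$ have measure
\[
\lesssim D^2\eta+D^2\eta^{-100}/n\lesssim D^{-2}.
\]
As $u_k^*\lesssim\|P_kf\|_2$ everywhere, it follows that
\[
\int_{E_I}\sum_{\kappa_n(x)<k\le k^*}u_k^*(x)^2\,dx\lesssim(\eta^2+D^{-2})\sum_k\|P_kf\|_2^2\lesssim D^{-2}.
\]
So the integrand is at most $1/D$ off a set of measure $O(1/D)$.

For distinct $\ell,\ell'\in\LL_{2n}$, add to this exceptional set the $x$ at which $|\ell-\ell'|$ is less than $n^{-3}$ times its maximum on $[0,1]$. This adds measure $O(1/n)$ in all. By H\"older's inequality and \eqref{e:crude1}, the exceptional set contributes $O(D^{-1/(2q)}n^\epsilon)$, which is acceptable.

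Let $x$ be any other point. If $d_{2n}(x)\geq d_n(x)/2$, the sum $(T_{2n}-T_n)f(x)$ has $O(1)$ terms, so it is $O(D^{-1/2})$. Otherwise $d_n(x)$ is comparable to $|\ell(x)-\ell'(x)|$ for some distinct $\ell,\ell'\in\LL_{2n}$. On these points $\kappa_n$ takes only $O(n^2\log n)$ values. Corollary~\ref{c:small}, with $2n$ in place of $n$ and $k_1=\kappa_n$, finishes the proof.
\end{proof}

Fix an integer $B\geq2/c_1$. By Lemma~\ref{l:D1} and \eqref{e:pack}, the term \eqref{e:D1} has $L^q(E_\theta)$ norm $O(\theta[f]_p)$, which is summable in $\theta$.

\medskip

For the term \eqref{e:D2} we need to compare different scales. An average at a very small scale is nearly orthogonal to the averages along a line at scale one, unless the line points towards it.

\begin{lemma}\label{l:cross}
Let $0<\sigma<1/100$, $N=2^k$ and $z'=(x',\rho)$, where $|x'|\le30$, $\rho\le\sigma^7$ and $N\rho\geq\sigma^{-7}$. Put $\mathcal K(z)=\langle P_k\mu_z,P_k\mu_{z'}\rangle$. If the line $\ell$ is at distance at least $\sigma$ from $(x',0)$, then
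\[
\|\partial_x^i\partial_r^j\mathcal K\|_{L^2(\ell\cap([-2,3]\times[\frac14,4]))}\lesssim N^{i+j}\sigma,\qquad i,j\in\{0,1\}.
\]
\end{lemma}

\begin{proof}
In the stated rectangle, which we can assume that $\ell$ meets,
\[
N^{-i-j}\partial_x^i\partial_r^j\mathcal K(x,r)=\int g(x+ra)h(a)\,da.
\]
Here $g=N^{-i-j}(P_k^2\mu_{z'})^{(i+j)}$, and $h$ is the projection of $a^jd\mu(a)$ to the frequencies $N/8\le|\xi|\le8N$. We have
\[
\|h\|_2\lesssim1,\quad\|g\|_1+N^{-1}\|g'\|_1\lesssim1,\quad\|\widehat g\|_\infty\lesssim(N\rho)^{-1/2},
\]
and $|g(y)|\lesssim N^{-1}|y-x'|^{-2}$ for $|y-x'|\geq2\rho$. With $\chi(y)=\phi(4(y-x')/\sigma)$, it follows that $\|(1-\chi)g\|_2\lesssim\sigma$. So we can replace $g$ by $\chi g$.

Parametrize $\ell$ by $(x(t),r(t))$, and define $m(a)$, as in the proof of Lemma~\ref{l:line}. The signed distance from $(y,0)$ to $\ell$ is
\[
v(y)=r_0\cos\vartheta+(y-x_0)\sin\vartheta.
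\]
On the support of $\chi$ it has constant sign, and $\sigma/2\le|v|\lesssim1$. The key identity is
\[
v(x(t)+r(t)a)=r(t)m(a).
\]
Restrict to the half-lines where $v$ and $m$ have the sign of $v(x')$. Let $Y(y)$, $\tau(t)$ and $\alpha(a)$ be $\log|v(y)|$, $\log r(t)$ and $\log|m(a)|$, each divided by $\sin\vartheta$. (If $\ell$ is horizontal, take $\vartheta=0$, $Y=y/r_0$, $\tau=x(t)/r_0$ and $\alpha=a$.) Then
\[
Y(x(t)+r(t)a)=\tau(t)+\alpha(a),\qquad Y'=1/v,\quad\tau'=1/r,\quad\alpha'=1/m.
\]
Write $\chi g=H\circ Y$. In the variable $\tau$, our integral is the convolution of $H$ with a function of $L^2$ norm $O(1)$, because only $|m(a)|\lesssim1$ contributes. By Plancherel, it suffices to show that $\|\widehat H\|_\infty\lesssim\sigma$.

Since $\|H'\|_1=\|(\chi g)'\|_1\lesssim N$, this holds at frequencies $|\zeta|\geq N/\sigma$. For $|\zeta|\le N/\sigma$, write
\[
\widehat H(\zeta)=\int\chi g\,e(-\zeta Y)\,|v|^{-1}\,dy.
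\]
Replacing $\chi$ by $\chi_1(y)=\phi((y-x')/(2\rho))$ costs $O((\sigma N\rho)^{-1})$. What remains is at most $\|\widehat g\|_\infty\|\widehat b\|_1$, where
\[
b(y)=\chi_1(y)|v(y)|^{-1}e\bigl(-\zeta(Y(y)-Y'(x')y)\bigr).
\]
As $|Y''|\lesssim\sigma^{-2}$, we have
\[
\|\widehat b\|_1\lesssim\|b\|_2^{1/2}\|b'\|_2^{1/2}\lesssim\sigma^{-1}(1+N\rho^2\sigma^{-3})^{1/2}.
\]
Altogether $|\widehat H(\zeta)|\lesssim\sigma^{-1}(N\rho)^{-1/2}+\sigma^{-5/2}\rho^{1/2}\lesssim\sigma$.
\end{proof}

\begin{lemma}\label{l:D2}
There is a $c_2>0$ so that, for $f$ supported in $[-4,5]$,
\[
\|T_{\theta^{-B}}f\|_{L^q(E_\theta)}\lesssim\theta^{c_2}[f]_p.
\]
\end{lemma}

\begin{proof}
By \eqref{e:crude2} and \eqref{e:interp}, we can assume that $\theta$ is small and $|f|\le1$, and it suffices to obtain a bound $\theta^c$. Take $n=\theta^{-B}$, $D=\theta^{-1/2}$ and $\sigma=n^{-10}$. Let
\[
X=\bigcup_{I\in\mathcal I_\theta}\ \bigcup_{\ell\in\LL_n(I)}\{y\in60I:\dist((y,0),\ell)\le3\sigma|I|\}.
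\]
Each $\ell\in\LL_n(I)$ passes within $|I|/8$ of $Q_I$. If its set above is not empty, $\ell$ makes an angle $\gtrsim1$ with the horizontal, and the set has measure $O(\sigma|I|)$. So $|X|\lesssim n\sigma/\theta\le\theta$, by \eqref{e:pack}.

Let $S(x)^2$ be the sum of $u_k^*(x)^2$ over the $k$ that occur in $T_nf(x)$. We claim that
\begin{equation}\label{e:square}
\int_{E_\theta\setminus X}S^2\lesssim\theta\log n.
\end{equation}
This implies that $S^2\le1/D$ off a set of measure $O(\theta^{1/3})$. That set contributes $O(\theta^{1/(6q)-\epsilon})$, by H\"older's inequality and \eqref{e:crude2}. On the rest of $E_\theta$, apply Corollary~\ref{c:small} to each $I$, with $k_1=0$ after rescaling. By \eqref{e:pack}, the result is $O(\theta^{1/8-1/q})$. So the Lemma follows from the claim.

Fix $k$. Let $G$ be the set of $x\in E_\theta\setminus X$ for which $k$ occurs in $T_nf(x)$. Choose measurably a point $z_k(x)$ at which the supremum defining $u_k^*(x)$ is attained up to a factor of two. Set $L\varphi(x)=\one_G(x)AP_k\varphi(z_k(x))$. It suffices to show that
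\[
\|L\|_{2\to2}^2\lesssim\theta\log n,
\]
for we can then take $\varphi=(P_{k-1}+P_k+P_{k+1})f$ and sum over $k$.

Write $L=\sum_jL_j$, where $L_j$ is the restriction to the sets $E_I$ with $|I|=2^{-j}$. Since $|E_I|\le\theta|I|$, the bounds \eqref{e:band} and \eqref{e:tail} give $\|L_j\|^2\lesssim\theta$. The functions $L_j\varphi$ have disjoint supports, so we can discard the $O(\log n)$ indices with $1<2^{k-j}\le n^{71}$. In the expansion
\[
\|L^*g\|_2^2=\sum_{j,j'}\langle L_j^*g,L_{j'}^*g\rangle,
\]
the terms with $2^{|j-j'|}\le n^{71}$ contribute $O(\theta\log n\,\|g\|_2^2)$.

For the other terms, consider $I,I'\in\mathcal I_\theta$ with $|I'|<n^{-71}|I|$, and $x'\in G\cap E_{I'}$. With $\mathcal K(z)=\langle P_k\mu_z,P_k\mu_{z_k(x')}\rangle$, we show that
\begin{equation}\label{e:far}
\|\mathcal K(z_k(x))\|_{L^2(G\cap E_I)}\lesssim n^{-6}|I|^{-1/2}\bigl(1+\dist(x',I)/|I|\bigr)^{-2}.
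\end{equation}
Rescale to $I=[0,1)$, and let $N\ge n^{142}$ be the rescaled value of $2^k$. If $|x'|>25$, then $|\mathcal K|\lesssim N^{-1}|x'|^{-2}$ on $Q^*$, which is enough. Otherwise, we use the Sobolev inequality on the square $R_z$ of side $1/N$ centered at $z$:
\[
|\mathcal K(z)|^2\lesssim N^2\sum_{i,j\in\{0,1\}}N^{-2(i+j)}\iint_{R_z}|\partial_x^i\partial_r^j\mathcal K|^2.
\]
Since $k\le\kappa_n(x)$, the square at $z_k(x)$ lies within $O(n^3/N)$ of $(x,\ell(x))$, for some $\ell\in\LL_n$. So these squares lie in $O(n)$ strips of radius $O(n^3/N)$, and any given point belongs to them for a set of $x$ of measure $O(n^3/N)$. Since $x'\notin X$, each strip is a union of parallel lines to which Lemma~\ref{l:cross} applies. Hence
\[
\int_{G\cap E_I}|\mathcal K(z_k(x))|^2\,dx\lesssim N^2\cdot n\cdot(n^3/N)^2\sigma^2=n^{-13},
\]
which proves \eqref{e:far}. By \eqref{e:far} and $|I|\le2|E_I|/\theta$, the remaining terms contribute
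\[
\lesssim n^{-6}\sum_{I\in\mathcal I_\theta}\|g\one_{E_I}\|_2\,|I|^{1/2}\inf_IMg\lesssim n^{-6}\theta^{-1/2}\|g\|_2\|Mg\|_2\lesssim\theta\|g\|_2^2.
\]
This proves \eqref{e:square}.
\end{proof}

The bounds for \eqref{e:D1} and \eqref{e:D2} are summable over dyadic $\theta$. Lemma~\ref{l:main} follows, and with it Theorem~\ref{t:main}.

\section{Proof of Theorem \ref{t:counter}}\label{s:counter}

The lines in Lemma~\ref{l:inverse} do occur. On the line $r=x/b$ we have
\[
\log(x+ra)=\log x+\log(1+a/b).
\]
So a measure on which $\tau\log(1+a/b)$ is nearly constant modulo one is mapped into a set on which $\tau\log y$ is nearly constant modulo one. We will arrange this for many $b$ at once, and pay for it with the factor $\omega$.

Let $\|t\|$ be the distance from $t$ to $\Z$, and set
\[
\|\psi\|_\omega=\sup_\xi\frac{(1+|\xi|)^{1/2}|\widehat\psi(\xi)|}{\omega(|\xi|)}.
\]
For a finite set $\Gamma\subset[1,2]$, let $\Phi(a)=(\log(1+a/b))_{b\in\Gamma}$. For nonzero $\mathbf n\in\Z^\Gamma$, the function
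\[
(\mathbf n\cdot\Phi)''(a)=-\sum_{b\in\Gamma}n_b(a+b)^{-2}
\]
is rational and not identically zero, so it has finitely many zeros. The Riemann--Lebesgue lemma and Weyl's criterion then give
\begin{equation}\label{e:equi}
\lim_{\tau\to\infty}\int_1^2\psi(a)\beta(\tau\Phi(a))\,da=\int_1^2\psi\int_{\TT^\Gamma}\beta
\end{equation}
for integrable $\psi$ and Riemann integrable $\beta$.

\begin{lemma}\label{l:step}
Let $\psi\geq0$ be smooth and supported in $[1,2]$, let $\beta$ be a trigonometric polynomial on $\TT^\Gamma$ of mean one, and let $\epsilon>0$. There is a smooth $0\le\tilde\psi\le\psi$ so that
\[
\|\psi-\tilde\psi\|_1+\|\psi-\tilde\psi\|_\omega<\epsilon,\qquad\lim_{\tau\to\infty}\|\tilde\psi\cdot\beta(\tau\Phi)-\tilde\psi\|_\omega=0.
\]
\end{lemma}

\begin{proof}
Multiply $\psi$ by $1-\phi((a-a_0)/h)$, for each of the finitely many real $a_0$ at which $(\mathbf n\cdot\Phi)''$ vanishes for some nonzero frequency $\mathbf n$ of $\beta$. Call the result $\tilde\psi$. Then $\psi-\tilde\psi$ has $L^1$ norm $O(h)$ and total variation $O(1)$, so $\|\psi-\tilde\psi\|_\omega\lesssim h^{1/2}$. Fix $h$ small.

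For each such $\mathbf n$, and $\tau\ge1$,
\[
\Bigl|\int\tilde\psi(a)e(\tau\,\mathbf n\cdot\Phi(a)-\xi a)\,da\Bigr|\lesssim(\tau+|\xi|)^{-1/2},
\]
with a constant independent of $\tau$ and $\xi$. This is van der Corput's lemma when $|\xi|\lesssim\tau$, and integration by parts otherwise. Since $\omega$ tends to infinity, the quotient of the right side by $\omega(|\xi|)(1+|\xi|)^{-1/2}$ tends to zero uniformly in $\xi$.
\end{proof}

Start with $\tau_0=1$ and a smooth probability density $\psi_0$ supported in $[1,2]$. At stage $j\geq1$, choose a finite $\Gamma_j\subset[1,2]$ and labels $t_j(b)\in4^{-j}\Z/\Z$, for $b\in\Gamma_j$, so that every label occurs in every subinterval of $[1,2]$ of length $4^{-j}/\tau_{j-1}$. Let $\beta_j\geq0$ be a product of translated Fej\'er kernels on $\TT^{\Gamma_j}$, of mean one, with mass less than $4^{-j}/3$ outside the closed cube of radius $4^{-j}$ about $(t_j(b))_b$.

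Apply Lemma~\ref{l:step} to $\psi_{j-1}$ and $\beta_j$, with $\Phi$ formed from $\Gamma_j$, and set
\begin{align*}
\psi_j&=\tilde\psi_{j-1}\cdot\beta_j(\tau_j\Phi),\\
U_j&=\{a\in[1,2]:\|\tau_j\log(1+a/b)-t_j(b)\|>4^{-j}\text{ for some }b\in\Gamma_j\}.
\end{align*}
Take $\epsilon$ small, and then $\tau_j>\tau_{j-1}$ large. By the Lemma and \eqref{e:equi}, we can ensure that
\[
\|\psi_j-\psi_{j-1}\|_\omega\le4^{-j},\qquad\int_{U_j}\psi_j\le4^{-j},\qquad\Bigl|\int_U(\psi_j-\psi_{j-1})\Bigr|\le4^{-j},
\]
the last for $U=[1,2],U_1,\dots,U_{j-1}$. The masses of the $\psi_j$ stay between $2/3$ and $4/3$, and their Fourier transforms converge. So $\psi_j$ converges weakly to a nonzero positive measure, which we normalize to obtain $\mu$. Then $\|\mu\|_\omega<\infty$, which is the first property.

The sets $U_j$ are open in $[1,2]$, so $\mu(U_j)\lesssim4^{-j}$. By the Borel--Cantelli lemma, $\mu$-almost every $a$ lies in only finitely many of them. Define the Lebesgue null set
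\[
F_0=\{y>0:\|\tau_j\log y\|\le3\cdot4^{-j}\text{ for all large }j\}.
\]
Given $x>0$, start from $b_0=1$ and choose $b_j\in\Gamma_j$ with
\[
|b_j-b_{j-1}|\le4^{-j}/\tau_{j-1},\qquad\|\tau_j\log x+t_j(b_j)\|\le4^{-j}.
\]
The limit $b$ satisfies $|b-b_j|\le4^{-j}/\tau_j$. Take $r=x/b$. Since $|\partial_b\log(1+a/b)|\le1$, we have for $a\notin U_j$ that
\[
\|\tau_j\log(x+ra)\|=\|\tau_j\log x+\tau_j\log(1+a/b)\|\le3\cdot4^{-j}.
\]
So $x+ra\in F_0$ for $\mu$-almost every $a$, and $F=F_0+\Z$ has the second property for every real $x$. Finally, $\MM_\mu\one_V\equiv1$ for every open $V\supset F$, and $V$ can have finite measure. Approximating $\one_V$ from below shows that no $L^p$ bound with $p<\infty$ holds, even for continuous functions. This completes the proof.

\medskip

We close with a comment on higher dimensions. For nondecreasing $\omega$, the product of $d$ copies of this measure has the same decay on $\R^d$, and $F\times\R^{d-1}$ shows that its maximal operator is unbounded for all finite $p$. So the exponent $1/2$ in Theorem~\ref{t:RdF} cannot be lowered in any dimension. We do not know whether Theorem~\ref{t:main} holds for $d\geq2$, where it would contain Bourgain's circular maximal theorem. The first obstacle is Lemma~\ref{l:inverse}, whose proof uses that the Littlewood--Paley pieces of $\mu$ are bounded in $L^2$. That follows from \eqref{e:decay} only on the line.

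\end{document}
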